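\documentclass[12pt]{article}
\usepackage{latexsym, amssymb, amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{ques}{Question}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\E}{\mathbb{E}}
\begin{document}
\title{\textbf{The Geometric Genus of the Moduli Space of Pointed Curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The moduli spaces of curves carry many pluricanonical forms. Harris, Mumford and Eisenbud showed that $\M_g$ is of general type for $g\geq 24$ (see \cite{HM}, \cite{EH}). The same is now known for $g=22,23$ (cf. \cite{FJP}) and even for $g=19$ (cf. \cite{NA}), whereas $\M_{16}$ is uniruled (cf. \cite{FV}). For pointed curves, Logan proved in \cite{Lo} that only finitely many of the spaces $\M_{g,n}$ with $g\geq 4$ fail to be of general type. These results rest on inequalities between divisor classes. They produce sections of some high multiple of the canonical bundle, and they leave open whether there is a canonical form, that is, whether the {\sl geometric genus} $p_g(\M_{g,n})$ of a smooth projective model is positive. Unlike the higher plurigenera, this number is part of the cohomology and governs the zero-cycles of the moduli space.

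The known examples are of two kinds. There is a canonical form on $\M_{10,10}$, which owes its existence to the divisor of $K3$ sections in $\M_{10}$ (cf. \cite{FP}). Then there are the forms obtained by restricting Siegel cusp forms, such as those on $\M_{1,11}$ and $\M_{2,14}$ (see \cite{FaP}, and \cite{CLPW} for holomorphic forms of low degree in general). Cusp forms of degree $g$ have weight at least $g/2$ (cf. \cite{Fr2}, \cite{We}), and for this reason they can give a canonical form on $\M_{g,n}$ only when $n\geq g(g/2-13)$. As far as we know, no construction with fewer than quadratically many marked points has been available. We show that one marked point for each handle is enough, up to an additive constant:

\begin{thm}
Let $g\geq 3$.
\begin{itemize}
\item[1.] There is an integer $n$ with $g\leq n\leq g+24$ such that $p_g(\M_{g,n})>0$.
\item[2.] There is a constant $n_0$, independent of $g$, such that $p_g(\M_{g,n})>0$ for every even $n\geq g+n_0$.
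\end{itemize}
\end{thm}

The tautological zero-cycles on $\Mb_{g,n}$ span a line (cf. \cite{GV}), while Pandharipande and Schmitt expect the full Chow group to be of infinite rank for all but finitely many $(g,n)$ with $g\geq 1$ (see \cite{PS}). Theorem 1 confirms this in an explicit half-plane:

\begin{cor}
For $g\geq 3$ and $n\geq g+24$, every smooth projective model of $\M_{g,n}$ has a non-zero holomorphic form of positive degree, and $A_0(\Mb_{g,n})\otimes \mathbb Q$ is infinite-dimensional.
\end{cor}

Our method does not reach the range $n<g$, and in particular it does not decide whether $\M_g$ itself has a canonical form. We explain the obstacle in the last section.

\section{Modular forms and canonical forms on $\M_{g,n}$}
The canonical forms of Theorem 1 come from vector-valued modular forms on $\M_g$ whose weight does not depend on the genus. In this section we carry out this reduction and outline the rest of the argument.

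We work over $\mathbb C$, and line bundles on $\Mb_g$ and $\Mb_{g,n}$ are taken on the moduli stacks. Let $\E$ and $\E_2$ be the bundles on $\Mb_g$ with fibres $H^0(C,\omega_C)$ and $H^0(C,\omega_C^{2})$, let $\lambda=\det \E$, and let $\delta$ be the total boundary. We use Mumford's isomorphism (cf. \cite{Mu}, Theorem 5.10)
\begin{equation}
\det \E_2\simeq \lambda^{13}(-\delta).
\end{equation}
Let $f:\Mb_{g,n}\rightarrow \Mb_g$ be the forgetful map. Denote by $K_i$ the pull-back of the relative dualizing sheaf of $\Mb_{g,1}\rightarrow \Mb_g$ under the map which keeps only the $i$-th point, and by $\delta_{0:S}$ the divisor of curves with a rational tail marked by $S$. The canonical class of $\Mb_{g,n}$ is $13\lambda+\sum \psi_i$ minus twice the boundary (cf. \cite{ACG}, Chapter XIII). Since $\psi_i=K_i+\sum_{S\ni i}\delta_{0:S}$ and the boundary is $f^*\delta+\sum_S\delta_{0:S}$, we have
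\begin{equation}
K_{\Mb_{g,n}}=f^*(13\lambda-2\delta)+\sum_{i=1}^nK_i+\sum_{|S|\geq 2}(|S|-2)\,\delta_{0:S}.
\end{equation}
As in \cite{Lo}, one copy of $\lambda$ can be absorbed by $g$ marked points:

\begin{prop}
Let $g\geq 3$ and $m\geq 0$. If the bundle $\lambda^{14}(-2\delta)\otimes \E^{\otimes m}$ on $\Mb_g$ has a non-zero holomorphic section, then $p_g(\M_{g,g+m})>0$.
\end{prop}
\textsl{Proof: } Put $n=g+m$. The inclusion $\lambda\subseteq \E^{\otimes g}$ gives a non-zero section of $\lambda^{13}(-2\delta)\otimes \E^{\otimes n}$. We pull it back by $f$ and apply the evaluation maps $f^*\E\rightarrow K_i$. The result is non-zero, because $H^0(C,\omega_C)^{\otimes n}=H^0(C^n,\omega_{C^n})$ for a smooth curve $C$. By (2) we obtain a non-zero holomorphic form of top degree on the stack $\Mb_{g,n}$. This form is square integrable, since the stack is a compact orbifold. The general pointed curve has no automorphisms, so a dense Zariski open subset of the stack is also an open subset of any smooth projective model. A square integrable holomorphic form of top degree on such a subset extends holomorphically to the model.\hfill $\Box$
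\vskip10pt

In Section 4 we attach to three differentials $p_1,p_2,p_3$ on a stable curve a determinant with values in $\lambda^{10}(-\delta)$. In Section 5 we use it as the coefficient of a theta series of the lattice $E_8$, which adds $4$ to the weight. The outcome is a function $\Phi(C,Z)$ of the curve and of an auxiliary vector $Z$. The first part of Theorem 1 will follow from Prop.2.1 and two statements about the Taylor expansion of $\Phi$ in $Z$:
\newline
$\bullet$ $\alpha)$ If the first non-zero term has degree $m$, then it gives a non-zero section of $\lambda^{14}(-2\delta)\otimes\E^{\otimes m}$.
\newline
$\bullet$ $\beta)$ In every genus there is a non-zero term of degree at most $24$.
\newline
The main point is $\beta)$, since the terms of the series are far from independent on the Jacobian locus. We prove it by specializing to a reducible curve on which the relevant terms can be summed.

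Several of the ingredients have a history. Theta series with harmonic coefficients were used by Freitag to construct differential forms on Siegel modular varieties (see \cite{Fr1}). That the leading Taylor coefficient of a Jacobi form is modular is a principle from \cite{EZ}. The multiplication map by three differentials occurs in the work of Colombo and Pirola \cite{CP}, and a lattice sum weighted by its determinant is modelled on the integrand of the topological string on a six-dimensional torus (cf. \cite{BCOV}). Degenerate curves were used to show that Siegel modular forms do not vanish on Jacobians in \cite{I} and \cite{CSB}.

\section{Theta series and periods of degenerating curves}
We collect here the two classical results on which the construction is based.

Let $L$ be the lattice $E_8$. We extend its inner product $(\ ,\ )$ bilinearly to $L_{\mathbb C}$, and write $|x|^2=(x,x)$ for $x\in L$. Indices attached to a curve of genus $g$ run from $0$ to $g-1$. For $\Omega$ in the Siegel upper half-space, $X=(x_i)\in L^g$ and $Z=(z_i)\in L_{\mathbb C}^g$ we set
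$$q(X)=\exp\Bigl(\pi \sqrt{-1}\sum_{i,j}(x_i,x_j)\Omega_{ij}\Bigr),\qquad \mathbf e(X,Z)=\exp\Bigl(2\pi \sqrt{-1}\sum_i(x_i,z_i)\Bigr),$$
and $\Theta(\Omega,Z)=\sum_{X\in L^g}q(X)\,\mathbf e(X,Z)$. As $L$ is even and unimodular of rank $8$, this is a Jacobi form for the whole modular group (cf. \cite{Fr2}, \cite{Zi}):

\begin{prop}
Let $\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{smallmatrix}\right)\in {\rm Sp}_{2g}(\mathbb Z)$ and $J=\mathsf C\Omega+\mathsf D$. Then
$$\Theta\bigl((\mathsf A\Omega+\mathsf B)J^{-1},{}^tJ^{-1}Z\bigr)=\det(J)^4\exp\Bigl(\pi\sqrt{-1}\sum_{i,j}(J^{-1}\mathsf C)_{ij}(z_i,z_j)\Bigr)\,\Theta(\Omega,Z).$$
\end{prop}

A {\sl marking} of a smooth curve $C$ is a symplectic basis $A_i,B_i$ of $H_1(C,\mathbb Z)$. It determines a basis $\omega_i$ of $\E_C=H^0(C,\omega_C)$ with $\int_{A_i}\omega_j=\delta_{ij}$, and the period matrix $\Omega_{ij}=\int_{B_i}\omega_j$. We regard $Z$ as the linear map $\E_C\rightarrow L_{\mathbb C}$ sending $\omega_i$ to $z_i$. A change of marking acts on the column $(\omega_i)$ by ${}^tJ^{-1}$. Hence Prop.3.1 says that the $\lambda^4$-valued function
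\begin{equation}
\Theta(\Omega,Z)\,(\omega_0\wedge\ldots\wedge\omega_{g-1})^{4}\quad\mbox{ on }\ \E_C^{\vee}\otimes L_{\mathbb C}
\end{equation}
is independent of the marking, up to the exponential of a linear combination of the products $(z_i,z_j)$.

Next, let $C_0$ be a stable curve and let $B$ be a small polydisk which is the base of its versal deformation. For each node $e$ there is a coordinate $t_e$ on $B$ such that the family has local equation $\xi\eta=t_e$ at $e$. The product of the $t_e$ is an equation for $\delta$. We orient the vanishing cycles, and we call a marking of a nearby smooth fibre {\sl adapted} if the vanishing cycle of each node $e$ is homologous to a combination $\sum_ik_i(e)A_i$. Adapted markings exist since the vanishing cycles are disjoint. For a separating node all the integers $k_i(e)$ are zero. The behaviour of the periods is as follows (cf. \cite{Fay}, Chapter III, and \cite{HN}):

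\begin{prop}
For an adapted marking, the differentials $\omega_i$ extend to a holomorphic frame of $\E$ over $B$. On the fibres over $t_e=0$, the residues of $\omega_i$ at $e$ are $\pm k_i(e)/2\pi\sqrt{-1}$. There are holomorphic functions $h_{ij}$ on $B$ such that
$$\Omega_{ij}=\frac{1}{2\pi\sqrt{-1}}\sum_ek_i(e)k_j(e)\log t_e+h_{ij}.$$
\end{prop}

For $X\in L^g$ we call $X_e:=\sum_ik_i(e)x_i\in L$ the {\sl flow of $X$ through $e$}. By Prop.3.2,
\begin{equation}
q(X)=U(X)\prod_et_e^{|X_e|^2/2},\quad\mbox{ where }\ U(X)=\exp\Bigl(\pi\sqrt{-1}\sum_{i,j}(x_i,x_j)h_{ij}\Bigr).
\end{equation}
Thus $q(X)$ is holomorphic on $B$, and $U(X)$ is nowhere zero.
\vskip6pt
\noindent\textbf{Remark: } Up to a constant factor, $\mbox{Im }\Omega$ is the Gram matrix of the $\omega_i$ for the $L^2$-norm. Integrating only over the complement of a neighbourhood of the nodes, we see that after shrinking $B$ its eigenvalues are bounded below by a positive constant. Therefore a series $\sum_XP(X)q(X)\mathbf e(X,Z)$, in which $P$ is a polynomial with coefficients holomorphic on $B$, converges locally uniformly on $B\times L_{\mathbb C}^g$. Its Taylor coefficients can be computed term by term.

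\section{The determinant of three differentials}
We define the determinant announced in Section 2, and we compute it on one particular stable curve.

Let $C$ be a stable curve of genus $g\geq 3$ and let $p=(p_1,p_2,p_3)\in \E_C^{\oplus 3}$. Consider the complex
\begin{equation}
\mathbb C^3\stackrel{\kappa_p}{\longrightarrow}\E_C^{\oplus 3}\stackrel{\mu_p}{\longrightarrow}H^0(C,\omega_C^2),
\end{equation}
where $\kappa_p(c)=c\times p$ is the cross product and $\mu_p(\eta)=p_1\eta_1+p_2\eta_2+p_3\eta_3$. The three spaces have dimensions $3$, $3g$ and $3g-3$. If the $p_a$ span a space of dimension at least $2$, then $\kappa_p$ is injective and identifies $\det(\mbox{Coker }\kappa_p)$ with $\lambda^3$. In this case we let $D(C,p)$ be the determinant of the map $\mbox{Coker }\kappa_p\rightarrow H^0(C,\omega_C^2)$ induced by $\mu_p$. By (1), it lies in the fibre of
$$\det\E_2\otimes\lambda^{-3}\simeq\lambda^{10}(-\delta).$$

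\begin{prop}
The determinant $D$ extends to a holomorphic function on the total space of $\E^{\oplus 3}$ over $\Mb_g$, with values in $\lambda^{10}(-\delta)$. On each fibre it is a homogeneous polynomial of degree $3g-6$. If $p_1,p_2,p_3$ all have residue zero at some node of $C$, then $D(C,p)=0$.
\end{prop}
\textsl{Proof: } The triples spanning at most a line have codimension $2g-2\geq 2$, so $D$ extends by Hartogs' theorem. Replacing $p$ by $sp$ multiplies both $\mu_p$ and $\kappa_p$ by $s$, and hence multiplies $D$ by $s^{3g-3}s^{-3}$.

If the $p_a$ have residue zero at a node, then as sections of $\omega_C$ they vanish there. Since $\omega_C^2$ is base point free, $\mu_p$ is not surjective. Such triples form a vector space whose general element spans at least a plane, because $g-1\geq 2$. So $D$ vanishes on all of it.\hfill $\Box$
\vskip10pt

From now on $C_0$ denotes a stable curve with the following dual graph:
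\begin{center}
\begin{picture}(300,100)
\put(20,70){\circle*{5}}
\put(90,70){\circle*{5}}
\put(160,70){\circle*{5}}
\put(210,70){\circle*{5}}
\put(280,70){\circle*{5}}
\qbezier(20,70)(55,95)(90,70)
\qbezier(20,70)(55,45)(90,70)
\qbezier(90,70)(125,95)(160,70)
\qbezier(90,70)(125,45)(160,70)
\qbezier(210,70)(245,95)(280,70)
\qbezier(210,70)(245,45)(280,70)
\put(177,69){$\ldots$}
\put(20,70){\line(0,-1){45}}
\put(20,25){\line(1,0){260}}
\put(280,70){\line(0,-1){45}}
\put(2,72){$Y_0$}
\put(84,80){$Y_1$}
\put(156,80){$Y_2$}
\put(285,72){$Y_{g-1}$}
\put(50,88){$e_1$}
\put(50,45){$e_1'$}
\put(120,88){$e_2$}
\put(120,45){$e_2'$}
\put(235,89){$e_{g-1}$}
\put(235,45){$e_{g-1}'$}
\put(145,12){$e_0$}
\end{picture}
\end{center}
$$C_0:=Y_0\cup Y_1\cup\ldots\cup Y_{g-1}.$$
The $Y_j$ are smooth rational curves. For $1\leq j\leq g-1$ the components $Y_{j-1}$ and $Y_j$ meet at two nodes $e_j$ and $e_j'$, and one further node $e_0$ joins $Y_{g-1}$ to $Y_0$. The positions of the nodes on the components are arbitrary. We orient $e_j$ and $e_j'$ from $Y_{j-1}$ to $Y_j$, and $e_0$ from $Y_{g-1}$ to $Y_0$. We fix an adapted marking in which $A_i$ is the vanishing cycle of $e_i$. The flows are then
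\begin{equation}
X_{e_0}=x_0,\qquad X_{e_j}=x_j,\qquad X_{e_j'}=x_0-x_j\qquad (1\leq j\leq g-1).
\end{equation}
For $j\geq 1$, the differential $\omega_j$ on $C_0$ has poles only at $e_j$ and $e_j'$. It is non-zero on $Y_{j-1}$ and on $Y_j$, and it is zero on all other components.

\begin{prop}
Write $p=\sum_ir_i\omega_i$ with $r_i\in\mathbb C^3$. Then, up to a non-zero constant factor,
$$D(C_0,p)=\prod_{j=2}^{g-1}\det(r_0,r_{j-1},r_j).$$
\end{prop}
\textsl{Proof: } We have $\omega_i\omega_j=0$ for $i,j\geq 1$ with $|i-j|\geq 2$. The remaining products are
$$\omega_i^2\ \ (i\geq 0),\qquad \omega_0\omega_j\ \ (j\geq 1),\qquad \omega_{j-1}\omega_j\ \ (j\geq 2).$$
There are $3g-3$ of them, and we claim that they form a basis of $H^0(C_0,\omega_{C_0}^2)$. Suppose there is a linear relation among them. Evaluating at $e_i$ shows that $\omega_i^2$ does not occur, and then evaluating at $e_j'$ shows that $\omega_0\omega_j$ does not occur. Finally, $\omega_{j-1}\omega_j$ is non-zero and supported on $Y_{j-1}$, so these last products are independent.

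For $\eta=\sum_iy_i\omega_i$ with $y_i\in\mathbb C^3$, the coordinates of $\mu_p(\eta)$ in this basis are
$$r_0\cdot y_0,\qquad r_1\cdot y_1,\qquad r_0\cdot y_1+r_1\cdot y_0,$$
followed, for $j=2,\ldots,g-1$, by
$$r_0\cdot y_j+r_j\cdot y_0,\qquad r_{j-1}\cdot y_j+r_j\cdot y_{j-1},\qquad r_j\cdot y_j.$$
Assume that $r_0$ and $r_1$ are independent. Then the first three forms are independent, and their common zeros in $\mathbb C^3\oplus\mathbb C^3$ are the pairs $(c\times r_0,c\times r_1)$. Hence the map induced on $\mbox{Coker }\kappa_p$ is block triangular. Its first diagonal block is invertible, and the block belonging to $y_j$ has rows $r_0,r_{j-1},r_j$. So the polynomial $D(C_0,\cdot)$ is not zero, and it vanishes on each of the $g-2$ distinct irreducible cubics $\det(r_0,r_{j-1},r_j)=0$. Since its degree is $3(g-2)$, the formula follows.\hfill $\Box$

\begin{prop}
For $i,j\geq 1$ with $|i-j|\geq 2$, the value of $h_{ij}$ at $C_0$ is an integer.
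\end{prop}
\textsl{Proof: } In this case $h_{ij}=\Omega_{ij}$ by (6). Consider the one-parameter family in which all the $t_e$ are equal to $t$ and the other coordinates are zero. As the components of $C_0$ are rational, a cycle on a smooth fibre is determined modulo the $A$-cycles by its image in the dual graph. So $B_i$ is congruent to a loop which passes once through each of the necks at $e_i$ and $e_i'$, and otherwise follows fixed paths near $Y_{i-1}$ and $Y_i$ avoiding the other nodes. Modulo $\mathbb Z$, the period $\Omega_{ij}$ is the integral of $\omega_j$ over this loop. The section $\omega_j$ of the relative dualizing sheaf vanishes on $Y_{i-1}\cup Y_i$, so it is divisible by $t$ in the region swept out by the loops. The integral is therefore $O(|t\log t|)$.\hfill $\Box$

\section{The geometric genus of $\M_{g,n}$}
In this section we construct the function $\Phi$, we establish $\alpha)$ and $\beta)$, and we deduce Theorem 1.

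\subsection{The series $\Phi$}
Let $V\subseteq L_{\mathbb C}$ be a $3$-dimensional isotropic subspace with a basis $v_1,v_2,v_3$. Its orthogonal $V^{\perp}$ has dimension $5$ and contains $V$. On a marked curve $C$, each $X\in L^g$ gives a triple of differentials
$$p(X)=\sum_ir(x_i)\,\omega_i,\qquad\mbox{ where }\ r(x)=\bigl((x,v_1),(x,v_2),(x,v_3)\bigr).$$
For $Z\in\E_C^{\vee}\otimes V^{\perp}$ we define
\begin{equation}
\Phi(C,Z)=\sum_{X\in L^g}D(C,p(X))\,q(X)\,\mathbf e(X,Z)\,(\omega_0\wedge\ldots\wedge\omega_{g-1})^4,
\end{equation}
and we denote by $\Phi_m$ the term of degree $m$ in its Taylor expansion in $Z$. We write $\Phi_m\equiv 0$ if this term vanishes for all marked curves. The following proposition contains $\alpha)$.

\begin{prop}
Assume that one of the following holds:
\begin{itemize}
\item[a.] $\Phi_m\not\equiv 0$, and $\Phi_k\equiv 0$ for all $k<m$.
\item[b.] The restriction of $\Phi_m$ to $\E^{\vee}\otimes V$ does not vanish identically.
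\end{itemize}
Then $\lambda^{14}(-2\delta)\otimes\E^{\otimes m}$ has a non-zero holomorphic section on $\Mb_g$.
\end{prop}
\textsl{Proof: } \textbf{Step 1)} \textit{There is a section over $\M_g$.} The basis of $V$ identifies $\E_C^{\oplus 3}$ with the dual of $\E_C^{\vee}\otimes V$. So the polynomial $D(C,\cdot)$ defines a differential operator with constant coefficients on $\E_C^{\vee}\otimes V^{\perp}$, involving only derivatives in the directions of $\E_C^{\vee}\otimes V$. This operator is independent of the marking. It multiplies $\mathbf e(X,Z)$ by $(2\pi\sqrt{-1})^{3g-6}D(C,p(X))$. Hence, up to a constant, $\Phi$ is obtained by applying it to the restriction of (3).

For $z_i,z_j\in V^{\perp}$, the product $(z_i,z_j)$ does not change when vectors of $V$ are added to $z_i$ and $z_j$. The operator therefore commutes with multiplication by the exponential factor of Prop.3.1. It follows that a change of marking multiplies $\Phi$ by the exponential of a quadratic form in $Z$, and that this form vanishes on $\E_C^{\vee}\otimes V$.

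Put $W=V^{\perp}$ in case a., and $W=V$ in case b. In both cases the restriction of $\Phi_m$ to $\E^{\vee}\otimes W$ is independent of the marking. It is a non-zero holomorphic section over $\M_g$ of the bundle
$$\lambda^{14}(-\delta)\otimes\mbox{Sym}^m(\E\otimes W^{\vee}).$$

\noindent\textbf{Step 2)} \textit{This section extends to $\Mb_g$ and vanishes on the boundary.} We work on the versal deformation of an arbitrary stable curve, with an adapted marking. By Prop.3.2, Prop.4.1 and the Remark in Section 3, the series (7) is holomorphic on all of $B$, with values in $\lambda^{14}(-\delta)$. We claim that for every node $e$, each of its terms vanishes on $t_e=0$. If $X_e\neq 0$, then $t_e$ divides $q(X)$ by (4). If $X_e=0$, then the three differentials $p(X)$ have residue zero at $e$ by Prop.3.2, and $D(C,p(X))$ vanishes on $t_e=0$ by Prop.4.1. Thus $\Phi$ is divisible by $\prod_et_e$.

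We have found a non-zero section of $\lambda^{14}(-2\delta)\otimes\mbox{Sym}^m(\E\otimes W^{\vee})$. The second factor embeds in a direct sum of copies of $\E^{\otimes m}$, and the projection of our section to one of the summands is non-zero.\hfill $\Box$

\subsection{The subspace $V$}
Let $\epsilon_1,\ldots,\epsilon_8$ be the standard basis of $\mathbb R^8$. We realize $L$ as the union of the vectors in $\mathbb Z^8$ with even coordinate sum and the vectors in $(\mathbb Z+\frac12)^8$ with odd coordinate sum. We shall use the following elements of $L$:
$$u=\epsilon_1+\cdots+\epsilon_8,\qquad w=\epsilon_1+\epsilon_2+\epsilon_3-\epsilon_4,$$
$$\gamma_a=\tfrac12u-\epsilon_a\ \ (a=1,2,3),\qquad \gamma=\gamma_1+\gamma_2+\gamma_3.$$
The $\gamma_a$ are roots, and $(\gamma_a,\gamma_b)=1$ for $a\neq b$. Hence $(\gamma,\gamma_a)=4$, $|\gamma|^2=12$ and $|\gamma-\gamma_a|^2=6$.

\begin{prop}
1. The polynomial of degree $22$
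$$R(x)=\prod_{k=-9}^{8}\bigl((x,u)-k\bigr)\cdot\prod_{l=1}^{4}\bigl((x,w)-l\bigr)$$
is non-zero at $\gamma$ and vanishes at all other $x\in L$ with $|x|^2\leq 12$.
\newline
2. If $x\in L$ satisfies $|x|^2\leq 2$ and $|\gamma-x|^2\leq 6$, then $x\in\{\gamma_1,\gamma_2,\gamma_3\}$.
\end{prop}
\textsl{Proof: } 1. If $|x|^2\leq 12$, the integer $(x,u)$ has square at most $96$. So the first product vanishes unless $(x,u)=9$. In that case the coordinates $\xi_i$ of $x$ lie in $\mathbb Z+\frac12$, and
$$\sum_{i=1}^8(\xi_i-\tfrac12)(\xi_i-\tfrac32)=|x|^2-18+6\leq 0.$$
Every summand is non-negative, so every $\xi_i$ is $\frac12$ or $\frac32$. Thus $x=\frac32u-\sum_{i\in I}\epsilon_i$ for a set $I$ with three elements. Then $(x,w)=3-\sum_{i\in I}(\epsilon_i,w)$ lies between $0$ and $4$. It is zero precisely when $I=\{1,2,3\}$, that is, when $x=\gamma$.

2. Since $|\gamma|^2>6$, the vector $x$ is a root, and the second inequality reads $(x,\gamma)\geq 4$. Two distinct roots have inner product at most $1$, so $x$ is one of the $\gamma_a$.\hfill $\Box$
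\vskip10pt

The vectors $u,w,\gamma_1,\gamma_2,\gamma_3$ are linearly independent. Let $N\subseteq\mathbb R^8$ be the $6$-dimensional orthogonal complement of $u$ and $w$. The orthogonal projections of the $\gamma_a$ to $N$ span a $3$-dimensional space $\Sigma$. Choose an isometry $\sigma$ from $\Sigma$ onto its orthogonal complement in $N$, and set
\begin{equation}
V=\{s+\sqrt{-1}\,\sigma(s):s\in\Sigma\otimes\mathbb C\}.
\end{equation}
This subspace is isotropic, we have $u,w\in V^{\perp}$, and $V$ pairs perfectly with the span of the $\gamma_a$. We take the basis of $V$ for which $(\gamma_a,v_b)=\delta_{ab}$. The vectors $r(\gamma_a)$ are then the standard basis of $\mathbb C^3$, and $r(\gamma)=(1,1,1)$.

\subsection{The order of vanishing of $\Phi$}
We now expand $\Phi$ at the curve $C_0$ of Section 4. We trivialize $\lambda^{14}(-\delta)$ over $B$, and we complete the $t_e$ to a system of coordinates centred at $C_0$. For $X\in L^g$, let $c(X)$ be the coefficient of the monomial
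\begin{equation}
t_{e_0}^{6}\prod_{j=1}^{g-1}t_{e_j}\,t_{e_j'}^{3}
\end{equation}
in the Taylor series of $D(C,p(X))\,q(X)$. By (4) and (6), we have $c(X)=0$ unless
\begin{equation}
|x_0|^2\leq 12,\qquad |x_j|^2\leq 2,\qquad |x_0-x_j|^2\leq 6\qquad (1\leq j\leq g-1).
\end{equation}
In particular, only finitely many $c(X)$ are non-zero. When one of these inequalities is strict, $c(X)$ involves derivatives of the periods and of the determinant. We will not need to compute those terms.

\begin{prop}
Let $V$ be any $3$-dimensional isotropic subspace having a basis with $(\gamma_a,v_b)=\delta_{ab}$. Then there are $a,b\in\{1,2,3\}$ such that
$$T_{ab}:=\sum_{X:\ x_0=\gamma}c(X)\,(x_1,v_a)\,(x_{g-1},v_b)\neq 0.$$
\end{prop}
\textsl{Proof: } By (10) and Prop.5.2, we need only sum over the vectors
$$X=(\gamma,\gamma_{a_1},\ldots,\gamma_{a_{g-1}}),\qquad a_j\in\{1,2,3\}.$$
For these, all the inequalities (10) are equalities. By (4), $c(X)$ is then the value of $D(C,p(X))\,U(X)$ at $C_0$. According to Prop.4.2, up to a non-zero constant,
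$$D(C_0,p(X))=\prod_{j=2}^{g-1}S_{a_{j-1}a_j},\quad\mbox{ where }\ S=\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix}$$
is the matrix with entries $\det(r(\gamma),r(\gamma_a),r(\gamma_b))$. So we may assume that $a_{j-1}\neq a_j$ for all $j$. The inner products
$$(x_0,x_0)=12,\qquad (x_0,x_j)=4,\qquad (x_j,x_j)=2\qquad (j\geq 1),$$
$$(x_{j-1},x_j)=1\qquad (j\geq 2)$$
are then the same for all $X$. By Prop.4.3, the remaining inner products have no effect on the value of $U(X)$ at $C_0$. This value is therefore a non-zero constant, independent of $X$.

The factor $(x_1,v_a)(x_{g-1},v_b)$ selects the sequences with $a_1=a$ and $a_{g-1}=b$. We conclude that the matrix $(T_{ab})$ is a non-zero multiple of $S^{g-2}$. Since $S^3=-3S$, no power of $S$ vanishes.\hfill $\Box$
\vskip10pt

We can now assemble the pieces.
\vskip6pt
\noindent\textsl{Proof of Theorem 1: } 1. Take $V$ as in (8), and suppose that $\Phi_m\equiv 0$ for all $m\leq 24$. We differentiate (7) at $Z=0$ and extract the coefficient of (9). This gives
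$$\sum_{X\in L^g}c(X)P(X)=0$$
for every polynomial $P$ of degree at most $24$ in the linear forms $(x_i,v)$ with $v\in V^{\perp}$. Since $u,w,v_a,v_b\in V^{\perp}$, we may take
$$P(X)=R(x_0)\,(x_1,v_a)\,(x_{g-1},v_b).$$
By (10) and Prop.5.2 the sum equals $R(\gamma)T_{ab}$, and this contradicts Prop.5.3. We have proved $\beta)$. Prop.5.1 and Prop.2.1 now give $p_g(\M_{g,g+m})>0$ for some $m\leq 24$.

2. This time we let $V$ be general. Let $F$ be the finite set of non-zero vectors $x\in L$ with $|x|^2\leq 12$ and $x\neq\pm\gamma$. None of them is proportional to $\gamma$, because $k/6$ is not a rational square for $1\leq k\leq 5$. The construction (8) shows that any three independent real vectors pair perfectly with some isotropic $3$-space. Moreover, the variety of isotropic $3$-spaces in $\mathbb C^8$ is irreducible. Hence a general $V$ has a basis with $(\gamma_a,v_b)=\delta_{ab}$, and for each $x\in F$ it contains a vector $v_x$ with $(x,v_x)=0$ and $(\gamma,v_x)=1$.

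Put $n_0=|F|+2$. Let $n\geq g+n_0$ be even, and let $m=n-g$. Consider the homogeneous polynomial of degree $m$
$$P(X)=(x_0,v_1)^{m-n_0}\,(x_1,v_a)\,(x_{g-1},v_b)\prod_{x\in F}(x_0,v_x).$$
By (10), $c(X)P(X)=0$ unless $x_0=\pm\gamma$. We have $c(-X)=(-1)^{3g-6}c(X)$ and $m\equiv g \mbox{ mod } 2$, so $c(X)P(X)$ is an even function of $X$. Therefore
$$\sum_{X\in L^g}c(X)P(X)=2\,T_{ab},$$
which is non-zero for suitable $a$ and $b$. As $P$ involves only vectors of $V$, the restriction of $\Phi_m$ to $\E^{\vee}\otimes V$ does not vanish identically. We conclude by Prop.5.1 and Prop.2.1.\hfill $\Box$
\vskip10pt
\noindent\textsl{Proof of Corollary 1: } Choose $n'\leq g+24$ with $p_g(\M_{g,n'})>0$, and let $Y$ be a smooth projective model of $\M_{g,n'}$. For $n\geq n'$, the pull-back of a non-zero canonical form on $Y$ is a non-zero holomorphic form on any smooth projective model of $\M_{g,n}$.

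Suppose that $A_0(\Mb_{g,n})\otimes\mathbb Q$ is finite-dimensional. Then so is its quotient $A_0(\Mb_{g,n'})\otimes\mathbb Q$, which is thus spanned by finitely many points. It follows that $A_0(Y^{\circ})\otimes\mathbb Q=0$ for some dense open set $Y^{\circ}$ common to $\Mb_{g,n'}$ and $Y$. So $A_0(Y)\otimes\mathbb Q$ is supported on a proper closed subset. By the decomposition of the diagonal (cf. \cite{BS}) this forces $p_g(Y)=0$, a contradiction.\hfill $\Box$

\section{The constant term and the divisor of $K3$ sections}
We end with some comments on the number of marked points. Nothing in this section is used in the proofs.

The first $g$ points serve only to lower the weight from $14$ to $13$. An isotropic $3$-space already exists in dimension $6$, and a lattice of rank $6$ would give weight $10+3=13$ directly. But there is no positive definite even unimodular lattice of that rank, and the resulting forms live on finite covers of $\M_g$. This is why the construction says nothing about $n<g$.

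The remaining points account for the order $m$ of $\Phi$ at $Z=0$. Since $\Phi(C,-Z)=(-1)^g\Phi(C,Z)$, we have $m\equiv g\mbox{ mod } 2$, so the number $n=g+m$ is always even. The best possible case is $m=0$, in which $\Phi_0$ is a section of $\lambda^{14}(-2\delta)$. A Lefschetz pencil of curves of genus $g$ on a $K3$ surface has $\lambda=g+1$ and $\delta=6g+18$ (cf. \cite{FP}), so this line bundle has degree $2g-22$ on it. For $g\leq 9$ such pencils sweep out $\M_g$, and therefore $\Phi_0\equiv 0$.

For $g=10$ the pencils sweep out the divisor $\overline{\mathcal K}$ of $K3$ sections, whose class is $7\lambda-\delta_0-\cdots$ and which has degree $-1$ on them (cf. \cite{FP}). Hence $\Phi_0$ vanishes twice along $\overline{\mathcal K}$, and this uses up all of its weight. In genus $10$, then, either $\Phi_0\equiv 0$, or the theta series $\Phi_0$ is an equation in $\M_{10}$ for the closure of the locus of curves lying on a $K3$ surface. We have not been able to decide between the two.

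\begin{ques}
Let $g\geq 10$ be even and let $V$ be general. Is $\Phi_0\not\equiv 0$?
\end{ques}

An affirmative answer would give $p_g(\M_{g,g})>0$ for these genera. To obtain one along the lines of Section 5, one would have to control the terms which we eliminated by means of the polynomial $R$.

\begin{thebibliography}{CLPW}
\bibitem[ACG]{ACG} E. Arbarello, M. Cornalba, P. Griffiths, \textit{Geometry of algebraic curves, Volume II}, Grundlehren 268, Springer, 2011.
\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri, C. Vafa, \textit{Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).
\bibitem[BS]{BS} S. Bloch, V. Srinivas, \textit{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[CLPW]{CLPW} S. Canning, H. Larson, S. Payne, T. Willwacher, \textit{FA-modules of holomorphic forms on $\Mb_{g,n}$}, preprint, 2025.
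\bibitem[CSB]{CSB} G. Codogni, N. Shepherd-Barron, \textit{The non-existence of stable Schottky forms}, Compositio Math. 150 (2014).
\bibitem[CP]{CP} E. Colombo, G. P. Pirola, \textit{Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).
\bibitem[EZ]{EZ} M. Eichler, D. Zagier, \textit{The theory of Jacobi forms}, Progress in Math. 55, Birkh\"auser, 1985.
\bibitem[EH]{EH} D. Eisenbud, J. Harris, \textit{The Kodaira dimension of the moduli space of curves of genus $\geq 23$}, Invent. Math. 90 (1987).
\bibitem[FaP]{FaP} C. Faber, R. Pandharipande, \textit{Tautological and non-tautological cohomology of the moduli space of curves}, in: Handbook of Moduli, Volume I, 2013.
\bibitem[FJP]{FJP} G. Farkas, D. Jensen, S. Payne, \textit{The Kodaira dimensions of $\Mb_{22}$ and $\Mb_{23}$}, arXiv:2005.00622.
\bibitem[FP]{FP} G. Farkas, M. Popa, \textit{Effective divisors on $\Mb_g$, curves on $K3$ surfaces, and the slope conjecture}, J. Algebraic Geom. 14 (2005).
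\bibitem[FV]{FV} G. Farkas, A. Verra, \textit{The moduli space of curves of genus $16$ is uniruled}, arXiv:2610.12364.
\bibitem[Fay]{Fay} J. Fay, \textit{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.
\bibitem[Fr1]{Fr1} E. Freitag, \textit{Siegelsche Modulfunktionen}, Grundlehren 254, Springer, 1983.
\bibitem[Fr2]{Fr2} E. Freitag, \textit{Singular modular forms and theta relations}, Lecture Notes in Math. 1487, Springer, 1991.
\bibitem[HM]{HM} J. Harris, D. Mumford, \textit{On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982).
\bibitem[HN]{HN} X. Hu, C. Norton, \textit{General variational formulas for abelian differentials}, Int. Math. Res. Not. (2020).
\bibitem[I]{I} T. Ichikawa, \textit{The universal periods of curves and the Schottky problem}, Compositio Math. 85 (1993).
\bibitem[Lo]{Lo} A. Logan, \textit{The Kodaira dimension of moduli spaces of curves with marked points}, Amer. J. Math. 125 (2003).
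\bibitem[Mu]{Mu} D. Mumford, \textit{Stability of projective varieties}, Enseign. Math. 23 (1977).
\bibitem[NA]{NA} \textit{Non-abelian Brill-Noether divisors and the Kodaira dimension of $\Mb_{19}$ and $\Mb_{20}$}, arXiv:2612.45211.
\bibitem[PS]{PS} R. Pandharipande, J. Schmitt, \textit{Zero cycles on the moduli space of curves}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem[We]{We} R. Weissauer, \textit{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J. Reine Angew. Math. 343 (1983).
\bibitem[Zi]{Zi} C. Ziegler, \textit{Jacobi forms of higher degree}, Abh. Math. Sem. Univ. Hamburg 59 (1989).
\end{thebibliography}
\end{document}
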